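\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\Exp}{\mathrm{Exp}}

\title{Matching with Many Couples in Tight Markets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A large random market with few couples almost always has a stable matching. With a constant fraction of couples and many spare positions, it has none with constant probability. We show that this failure disappears when there are no spare positions. Suppose that $n$ hospitals have one position each, that preferences are uniformly random, and that there are between $n$ and $n+o(n)$ doctors. Then for every fixed share of doctors in couples, strictly between zero and one, a stable matching exists with probability tending to one. In fact the number of stable matchings diverges, and two of them differ at a constant fraction of the hospitals.
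\end{abstract}

\section{Introduction}

We study markets of hospitals and doctors in which a constant fraction of the doctors apply in couples. Without couples, the algorithm of \citet{GS} always finds a stable matching. With couples there may be none \citep{Roth}, and deciding whether there is one is NP-complete \citep{Ronn}. Clearinghouses nevertheless tend to find one \citep{RP}, which raises the question of whether a \emph{typical} large market has a stable matching.

\citet{KPR} proved that a random market with $n$ singles and $o(\sqrt n)$ couples has one with high probability. \citet{ABH10,ABH14} raised the number of couples to $n^{1-\epsilon}$, even for slowly vanishing $\epsilon$. They also proved a negative result. With $n$ singles, $n$ couples, $\lambda n$ hospitals of capacity one and uniformly random preferences, the probability that no stable matching exists stays bounded away from zero when $\lambda$ is a large constant. Other existence results for many couples change the question, by passing to a continuum of doctors \citep{AH,CKK} or by adjusting capacities \citep{NV,WXB}.

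Both positive results for random markets rely on a large supply of vacancies, which cuts short the chains of rejections that couples set off. \citet{ABH10} showed that without vacancies a single couple can destroy stability, if hospitals' preferences are adversarial. Among their open problems they raised the case of fewer hospitals, and they did not expect it to be more favorable. So there appeared to be two separate obstacles to stability: many couples, and few positions.

We show that, under random preferences, the two together are no obstacle at all. We keep the model of the negative result and remove the spare positions. There are $n$ hospitals and $n+d$ doctors, where $0\le d=o(n)$, and a fraction $\alpha\in(0,1)$ of the doctors belong to couples.
\begin{enumerate}
\item[1.] For every $\alpha$, a stable matching exists with probability tending to $1$.
\end{enumerate}
To our knowledge, this is the first result that gives an exactly stable matching with high probability when a constant fraction of the doctors have such complementary preferences. It also shows that fewer hospitals can help. The population of $n$ singles and $n$ couples that has no stable matching with constant probability among $\lambda n$ hospitals almost always has one among $3n$ hospitals.

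Our second result concerns uniqueness. Without couples, one extra doctor is enough to give almost every agent a unique stable partner \citep{AKL}. Any positive share of couples reverses this.
\begin{enumerate}
\item[2.] The number of stable matchings tends to infinity in probability. With high probability two of them differ at a constant fraction of the hospitals, which we compute as a function of $\alpha$.
\end{enumerate}
The fraction is about $16\%$ when a tenth of the doctors are in couples.

The proof gives no algorithm; it counts stable matchings. Counting them by integrals goes back to \citet{Knuth} and \citet{Pittel89}, and \citet{Pittel93} applied the second moment method to the roommates problem. There, odd preference cycles are the obstruction \citep{Tan}, and a random instance typically has no solution \citep{CM}. We also use cutoffs \citep{AL}, the small subgraph conditioning method \citep{RW,Janson}, and recursions on random trees together with their two-copy analysis \citep{AB}. The picture of many solutions with a fixed overlap is borrowed from random Boolean networks \citep{DP}. What is new is an exact formula for the second moment with couples, and a proof that in a tight market no short cycle can rule out stability.

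\section{Matching Markets with Couples}

\subsection{Model}

A market has a set $H$ of hospitals with one position each, a set $S$ of single doctors and a set $C$ of couples. An {\bf agent} is a single or a couple, and its {\bf size} $r\in\{1,2\}$ is its number of members. Hospitals rank doctors, singles rank hospitals, and couples rank ordered pairs of distinct hospitals. All rankings are strict, and everyone prefers being matched to being unmatched.

A {\bf matching} gives each agent either one hospital per member or nothing, and uses no hospital twice. A hospital is {\bf willing} to take a doctor if it is vacant, already employs her, or prefers her to its employee. A single {\bf blocks} if a hospital that she prefers to her assignment is willing to take her. A couple blocks if it prefers to its assignment a pair $(h,h')$ such that $h$ is willing to take its first member and $h'$ its second. A matching is {\bf stable} if no agent blocks. This is the definition of \citet{ABH10} with unit capacities.

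\subsection{Cutoffs}

It is convenient to work with a more general object. Each doctor holds a set of {\bf contracts} $(h,u)$, where $h\in H$ and $u>0$ is a {\bf score}. An {\bf option} of an agent consists of one contract of each of its members, and every option has a {\bf cost}. Hospitals like low scores and agents like low costs. A doctor may hold several contracts with one hospital, and an option may name the same hospital twice.

\begin{definition}
Let $y\in(0,\infty)^H$ be a vector of cutoffs. A contract $(h,u)$ is {\bf open} if $u\le y_h$, and an option is open if all its contracts are. Each agent {\bf demands} the contracts of its cheapest open option, if it has one. The vector $y$ is {\bf clearing} if at every hospital $h$ exactly one contract is demanded, and its score is $y_h$.
\end{definition}

\begin{lemma}\label{lem:cutoff}
Suppose each doctor holds exactly one contract with each hospital, and the rankings are those given by the scores and costs. Then the demands at a clearing vector form a stable matching, and different clearing vectors give different matchings.
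\end{lemma}
\begin{proof}
A hospital is willing to take a doctor exactly when their contract is open. So a blocking agent would have an open option better than its demand. The matching determines the cutoffs, since they are the scores of the matched doctors.
\end{proof}

\section{A Large Market Model}

In a {\bf random market} all rankings are independent and uniformly random.

\begin{definition}
A sequence of random markets is {\bf tight}, with share $\alpha\in(0,1)$, if the $n$-th market has $n$ hospitals and $n+d$ doctors, where $0\le d=o(n)$ and $2|C|/n\to\alpha$.
\end{definition}

The constants in our results come from the function
\[
g(x)=1-2x+(1-\alpha)\frac{x}{2-x}+\alpha\frac{x^2}{2-x^2},\qquad 0\le x\le1 .
\]
It is strictly convex, with $g(1/2)>0$, $g(1)=0$ and $g'(1)=2\alpha>0$. So it has exactly one root $x_*$ in $(0,1)$, and $x_*>1/2$ and $g'(x_*)<0$. Put $x_1=1/(2-x_*)$ and $x_2=1/(2-x_*^2)$. Using $g(x_*)=0$, one checks that
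\begin{equation}\label{eq:rho}
\rho:=1+x_*g'(x_*)=x_*^2\left((1-\alpha)x_1^2+2\alpha x_*^2x_2^2+\alpha x_2\right).
\end{equation}
The first expression shows that $\rho<1$ and the second that $\rho>0$.

\section{Stability}

\begin{theorem}\label{thm:main}
In every tight sequence of random markets, the probability that a stable matching exists tends to $1$.
\end{theorem}

By a diagonal argument, for given $\alpha$ and $\epsilon>0$ there is then an $\eta>0$ such that the failure probability is below $\epsilon$ in all large markets with $0\le d\le\eta n$.

\subsection{Intuition and Proof Sketch}

The negative result of \citet{ABH10} finds a couple, a single and two hospitals whose preferences run around a cycle. When positions are plentiful, nobody else applies to these hospitals and nothing breaks the cycle. In a tight market every hospital has applicants. A displaced doctor displaces another, and when the chain reaches a couple it splits, since both members move. Small changes therefore spread, and one expects the market to have many quite different stable states. In some of them an outside doctor takes one of the two hospitals and breaks the cycle.

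To make this precise we first let the contracts form a Poisson process, which makes the moments exactly computable. Let $X$ count the clearing vectors whose average lies in a suitable range. We show:

\smallskip\noindent{\bf (i) $\E X$ tends to infinity, and $\E X^2\le(1+o(1))(\E X)^2/(1-\rho)$.}

\smallskip\noindent This gives existence with constant probability. To do better we locate the source of the variance. A short cycle of options multiplies the expected number of clearing vectors by a factor $1+\delta$, which depends on the cycle and its surroundings.

\smallskip\noindent{\bf (ii) These factors account for all of the variance, so $X/\E X$ converges in distribution to their normalized product.}

\smallskip\noindent{\bf (iii) No factor is zero, and so the limit is positive.}

\smallskip\noindent Finally, a doctor in the Poisson market may hold two contracts with one hospital.

\smallskip\noindent{\bf (iv) Deleting the duplicates gives essentially the original market, and leaves many clearing vectors intact.}

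\subsection{Proof of Theorem \ref{thm:main}}

We write $\kappa$ for positive constants that do not depend on $n$ and may change from line to line, and $\Exp(1)$ for the exponential law with mean $1$. We use the Mecke equation \citep[Theorem 4.4]{LP}. For a Poisson process $\Pi$ with intensity $\mu$ and any $f\ge0$, it says that the sum of $f(\gamma_1,\dots,\gamma_j,\Pi)$ over tuples of distinct points of $\Pi$ has expectation
\[
\int\E f(\gamma_1,\dots,\gamma_j,\Pi\cup\{\gamma_1,\dots,\gamma_j\})\dd\mu^j .
\]

\subsubsection*{The Poisson market}

Define $\ell$ by $|S|e^{-\ell}+2|C|(2e^{-\ell}-e^{-2\ell})=d+1$, and put $\theta=(d+1)/n$. Then $e^{-\ell}=\Theta(\theta)$, so $\ell\to\infty$, $\ell=O(\log n)$ and $\ell\theta\to0$.

In the {\bf Poisson market}, the scores of the contracts between each doctor and each hospital form an independent Poisson process of rate $\ell/n$ on $(0,\infty)$. Each option of an agent of size $r$ has an independent exponential cost with mean $\ell^r$.

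Under fixed cutoffs $y$, the number of open contracts of a doctor is Poisson with mean
\[
Y=\frac{\ell}{n}\sum_h y_h .
\]
Call an agent {\bf unmatched} if it has no open option. Let $U$ be the number of doctors who belong to unmatched agents, and let $\pi(Y)=\Pr(U=d)$. We restrict $Y$ to the interval $J=[\ell,\ell+(d+1)^{-1/2}]$, and all estimates below are uniform on $J$. There $U=U_1+2U_2$, where $U_1$ and $U_2$ are independent binomials with means $\Theta(d+1)$, and $\E U=d+O(\sqrt{d+1})$. The Poisson approximation (for bounded $d$) and the de Moivre--Laplace theorem (for large $d$) give $\pi(Y)=\Theta((d+1)^{-1/2})$.

Let $X$ be the number of clearing vectors with $Y\in J$, and let $L=X/\E X$.

\begin{lemma}\label{lem:first}
$\displaystyle \E X=n\int_J\pi(Y)\frac{\dd Y}{Y}=\Theta\Big(\frac1{\ell\theta}\Big)$, which tends to infinity.
\end{lemma}
\begin{proof}
Apply the Mecke equation to the $n$ demanded contracts. Fix $y$ and an assignment of doctors to the hospitals. Suppose each member of an agent of size $r$ receives one extra open contract. The agent demands exactly these with probability
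\[
\Big(\E\frac1{1+\mathrm{Poisson}(Y)}\Big)^r=\frac{(1-e^{-Y})^r}{Y^r},
\]
which is $Y^{-r}$ times the probability of being matched. Summing over the sets of agents with $n$ members in total, and over the $n!$ assignments, gives $n!\,\pi(Y)Y^{-n}$. Finally, the measure $(\ell/n)^n\dd y$ induces $Y^{n-1}\dd Y/(n-1)!$.
\end{proof}

The {\bf planted law} $\Q$ is a law on pairs consisting of a market and one of its clearing vectors. It gives each event the expected number of vectors counted by $X$ for which the event holds, divided by $\E X$. Thus the market has density $L$ under $\Q$.

The last proof shows how to sample from $\Q$. Draw $Y\in J$ with density proportional to $\pi(Y)/Y$, and draw $y$ uniformly given $Y$. Draw the set of unmatched agents conditioned on $U=d$, and assign the other doctors to the hospitals uniformly at random. The agents are now independent. Each matched agent holds its assigned contracts $(h,y_h)$ in addition to Poisson ones, and is conditioned to demand them. Each of the others is conditioned to be unmatched. We record three consequences.

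\begin{enumerate}
\item[(Q1)] The vector $y$ consists of independent $\Exp(1)$ variables times a common factor that tends to $1$ in probability. Any fixed number of cutoffs converge in total variation to independent $\Exp(1)$ variables. Given $y$, any fixed agents are matched with probability $1-o(1)$, and $j$ given doctors are assigned to $j$ given hospitals with probability $(1+o(1))n^{-j}$.

\item[(Q2)] For a matched agent $a$, the number $A$ of open options is a product of $r$ independent Poisson$(Y)$ variables conditioned to be positive. Given $A$, the cost $v_a$ of the assigned option is exponential with mean $\ell^r/A$. Hence, given $y$ and the assignment, $v_a$ converges to $\Exp(1)$ in total variation and $\E v_a^4=O(1)$.

\item[(Q3)] Given also $v_a$ (taken to be $\infty$ if $a$ is unmatched), the other contracts and costs of $a$ have their original law, conditioned on no open option being cheaper than $v_a$. Adding contracts makes this event less likely. So by the Mecke equation, any given further contracts and options occur with at most their original intensity.

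Suppose that $v_a<\infty$ is fixed, and that these options share no contracts with each other or with the assigned option. The ratio of the two intensities is $0$ if one of them is open and cheaper than $v_a$. Otherwise it tends to $1$, because the conditioning event has probability $e^{-v_a}+o(1)$ with or without the additions.
\end{enumerate}

\subsubsection*{Pairs of clearing vectors}

Fix two cutoff vectors $y,y'$ with $Y,Y'\in J$; primes refer to $y'$. A contract is {\bf common} if it is open under both, and {\bf exclusive} to one of them if it is open only under that one. For each doctor, the numbers of contracts that are common, exclusive to $y$ and exclusive to $y'$ are independent Poisson variables with means
\[
I=\frac\ell n\sum_h\min(y_h,y'_h),\qquad F=Y-I,\qquad F'=Y'-I .
\]
The contracts demanded under $y$ or $y'$ are of five kinds. Some are demanded under both. Let $B$ and $B'$ count the common ones demanded only under $y$ and only under $y'$. Let $K$ and $K'$ count the ones exclusive to $y$ and to $y'$. Put
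\[
\Delta=K-B',\qquad \cA=\{U=U'=d,\ \Delta=0\}.
\]
Each of these counts is a sum of independent bounded contributions $K_a,\Delta_a,\dots$ of the agents, and their joint law depends only on $(I,F,F')$.

\begin{lemma}\label{lem:exact}
With both integrals restricted to $Y,Y'\in J$,
\begin{equation}\label{eq:second}
\E[X(X-1)]=n\int\E[KK';\cA]\,\frac{\dd I\dd F\dd F'}{IFF'}+2n\int_{F=0}\E[K';\cA]\,\frac{\dd I\dd F'}{IF'} .
\end{equation}
\end{lemma}
\begin{proof}
Consider a pair of clearing vectors that has $k$ hospitals with $y_h>y_h'$ and $k'$ hospitals with $y_h<y'_h$. Each of the former supplies one contract counted by $K$ and one counted by $B'$. Each of the latter supplies one counted by $K'$ and one counted by $B$. Each remaining hospital supplies one contract demanded under both vectors. The five totals have this form, for some $k$ and $k'$, exactly on $\cA$.

Apply the Mecke equation to these contracts. The {\bf pattern} of an agent lists the kinds of the contracts that each member demands. Suppose a pattern involves $i$ common contracts, $f$ exclusive to $y$ and $f'$ exclusive to $y'$. Add such contracts to the agent. The probability that it demands them as the pattern prescribes does not depend on their hospitals or scores. By the Mecke equation again, it is the probability of the pattern divided by $I^iF^fF'^{f'}$.

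Let $k,k'\ge1$. There are $n!/((n-k-k')!\,k!\,k'!)$ ways to divide the hospitals into the three classes. Given patterns with the right totals, there are $(n-k-k')!\,k!^2k'!^2$ ways to give hospitals to the contracts. Use the $n$ minima $\min(y_h,y'_h)$ and the $k+k'$ nonzero differences as coordinates. The intensity of the contracts then induces the measure
\[
\frac{I^{n-1}}{(n-1)!}\,\frac{F^{k-1}}{(k-1)!}\,\frac{F'^{k'-1}}{(k'-1)!}\dd I\dd F\dd F' .
\]
In total $n$ of the contracts are common, so we divide by $I^nF^kF'^{k'}$. The product of all these terms is $nkk'/(IFF')$ times the probability of $\cA\cap\{K=k,K'=k'\}$. Summing over $k,k'$ gives the first integral. If $k=0$ then $F=0$ and its factors are absent. This case and the symmetric one give the second integral.
\end{proof}

For the $j$-th member of an agent, let $i_j,f_j,f'_j$ be her numbers of common and exclusive contracts. The agent has $A=\prod_j(i_j+f_j)$ open options under $y$, it has $A'=\prod_j(i_j+f_j')$ under $y'$, and it has $\Omega=A+A'-\prod_ji_j$ under at least one of them. Given these numbers, the cheapest of the $\Omega$ options is uniform among them. If it is open under only one vector, the demand under the other is uniform among the options open there.

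The next lemma says that clearing vectors are rarely close to each other. It depends on the presence of couples.

\begin{lemma}\label{lem:near}
For small enough $\eta>0$, the region $F+F'\le\eta\ell$ contributes $O(\E X)$ to \eqref{eq:second}. For large $n$ this region includes the whole second integral.
\end{lemma}
\begin{proof}
The last claim holds because $|F-F'|\le1$. Put $p=F/\ell$ and $p'=F'/\ell$, and assume $\eta\le1/2$. Clearly $\Pr(K_a>0)=O(p)$ and $\Pr(K'_a>0)=O(p')$. Given the numbers of contracts, two given distinct options are the two demands with probability at most $1/(\Omega A')+1/(\Omega A)\le2/(AA')$. Hence
\[
\Pr(K_aK'_a>0)\le2\,\E\Big[\sum_j\frac{f_j}{i_j+1}\sum_j\frac{f'_j}{i_j+1}\Big]=O(pp').
\]

Suppose $\Delta_a>0$, so that $K_a>0$. If $a$ is matched under $y'$ then $\Delta_a=K_a'-B_a$, so $K'_a>0$ as well. If it is not, some member has a contract exclusive to $y$ and no common one, which has probability at most $2Fe^{-I}$. Therefore
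\[
\Pr(\Delta_a>0)\le O(pp')+o(p).
\]

Now let $a$ be a couple. Suppose that the cheapest of its $\Omega$ options consists of an exclusive contract of the first member and a common contract of the second. Suppose also that its demand under the other vector consists of two other common contracts. Then $\Delta_a=-1$, whichever vector the exclusive contract belongs to. Given the numbers of contracts, this event has probability
\[
\frac{i_2\cdot i_1(i_2-1)}{\Omega}\Big(\frac{f_1}{A'}+\frac{f'_1}{A}\Big).
\]
This is at least $\kappa(f_1+f'_1)/\ell$ when $i_1,i_2\in[\ell/4,2\ell]$ and all $f_j,f_j'\le\ell$. So with probability at least $\kappa(p+p')$, the couple is matched under $y$ and has $\Delta_a=-1$.

Condition on the set of agents unmatched under $y$, and suppose that $U=d$. The agents remain independent. For matched agents the bounds above still hold, with other constants. An unmatched agent has $K_a=0$, $\Delta_a\le0$ and $\Pr(K'_a>0)\le2\ell p'$. There are at most $d$ of these, and $d\ell=o(n)$. Since $|\Delta_a|\le2$ and at least $\kappa n$ couples are matched, for small $\eta$ we get
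\[
\prod_a\E e^{\Delta_a}\le e^{-\kappa n(p+p')}.
\]
Expand $KK'=\sum_{a,b}K_aK'_b$. Omitting one or two factors from this product changes it by a bounded factor, so $\E[KK'e^{\Delta}]=O(n^2pp')e^{-\kappa n(p+p')}$. Removing the conditioning,
\[
\E[KK';\cA]\le\pi(Y)\,O(n^2pp')\,e^{-\kappa n(p+p')}.
\]
Integrating in the variables $(Y,p,p')$ gives $O(n\int_J\pi(Y)\dd Y/\ell)=O(\E X)$. The second integral is bounded in the same way, using $\E[K';\cA]\le\pi(Y)O(np')e^{-\kappa np'}$.
\end{proof}

For the remaining pairs, fix $Y$ and $Y'$, write $I=x\ell$, and define $g_n(x)=\E\Delta/n$.

\begin{lemma}\label{lem:mean}
On compact subsets of $(0,1)$, $g_n\to g$ and $g_n'\to g'$ uniformly. For $x\le1/3$ and large $n$, $g_n(x)\ge1/4$.
\end{lemma}
\begin{proof}
Consider a doctor in an agent of size $r$, and let $q$ be the probability that she demands the same contract under both vectors. Her expected contribution to $\Delta$ is
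\[
(1-e^{-Y})^r(1-I/Y)-(1-e^{-Y'})^r\,I/Y'+q .
\]
The first two terms form a linear function of $x$ that tends to $1-2x$. This proves the last claim. Given the numbers of contracts, with all $i_j\ge1$, the probability $q$ is $i_1/\Omega$ for a single, and for the first member of a couple it is
\[
\frac1\Omega\Big(i_1i_2+\frac{i_1f_2}{i_1+f_1'}+\frac{i_1f'_2}{i_1+f_1}\Big).
\]
The leading terms are rational functions homogeneous of degree $0$, and the other two have degree $-1$. Except with probability $o(1/\ell)$, all the numbers are within $\ell^{2/3}$ of their means. So $q$ tends to $x/(2-x)$ and $x^2/(2-x^2)$ respectively. The derivative of $\E\phi(\mathrm{Poisson}(\mu))$ in $\mu$ is the expected forward difference of $\phi$, so the same estimate gives convergence of the derivatives.
\end{proof}

\begin{lemma}\label{lem:local}
Uniformly for $x$ in a compact subset of $(0,1)$, we have $\sigma^2:=\mathrm{Var}(\Delta)/n=\Theta(1)$ and
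\begin{align}
\Pr(\cA)&=\frac{\pi(Y)\pi(Y')}{\sqrt{2\pi n}\,\sigma}\Big(e^{-ng_n(x)^2/2\sigma^2}+o(1)\Big),\label{eq:lclt}\\
\Pr(\cA)&=O\Big(\frac{\pi(Y)\pi(Y')}{\sqrt n}\,e^{-\kappa ng_n(x)^2}\Big).\label{eq:tail}
\end{align}
\end{lemma}
\begin{proof}
Let $\phi_a(t,s,s')$ be the characteristic function of $(\Delta_a,U_a,U'_a)$ on $[-\pi,\pi]^3$, and let $\psi_a=\phi_a(t,0,0)\phi_a(0,s,0)\phi_a(0,0,s')$. For a single, the values $(0,0,0)$ and $(1,0,0)$ each have probability at least $\kappa$. The values $(0,1,0)$ and $(1,0,1)$ each have probability at least $\kappa\theta$. Hence $\sigma^2=\Theta(1)$, and for every single
\begin{equation}\label{eq:char}
|\phi_a|,\ |\psi_a|\le\exp\big(-\kappa(t^2+\theta s^2+\theta s'^2)\big).
\end{equation}

For every agent, $\Pr(U_a\ne0)$ and $\Pr(U'_a\neq0)$ are $O(\theta)$. Also $\Pr(U_aU'_a\ne0)=O(e^{-Y-F'}+\theta^2)=o(\theta)$. Writing each of the three complex exponentials as $1$ plus a remainder and expanding gives
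\[
|\phi_a-\psi_a|\le O(\theta)\,|t|(|s|+|s'|)+o(\theta)\,|ss'| .
\]
Now telescope $\prod_a\phi_a-\prod_a\psi_a$, apply \eqref{eq:char} to the remaining factors, and integrate. The variable $t$ has scale $n^{-1/2}$ and $s,s'$ have scale $(n\theta)^{-1/2}$. So Fourier inversion gives
\[
|\Pr(\cA)-\Pr(\Delta=0)\pi(Y)\pi(Y')|\le\frac{O(\sqrt\theta)+o(1)}{\sqrt n\,(d+1)} .
\]
The central limit theorem and \eqref{eq:char} with $s=s'=0$ give the usual local limit theorem for $\Pr(\Delta=0)$. This proves \eqref{eq:lclt}.

For \eqref{eq:tail}, split the agents into two groups, each containing about half of the singles. By \eqref{eq:char}, the sum of $(\Delta_a,U_a,U_a')$ over either group takes any one value with probability $O(n^{-1/2}(d+1)^{-1})$. If $\Delta=0$, then in one of the groups the sum of the $\Delta_a$ is at least $n|g_n(x)|/2$ from its mean. Apply Hoeffding's inequality to that group and the point bound to the other.
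\end{proof}

\begin{proposition}\label{prop:second}
We have $\limsup\E L^2\le1/(1-\rho)$. Moreover, for each $\gamma>0$, only $O(\E X)$ of the expectation \eqref{eq:second} comes from pairs in which $K$ or $K'$ differs from $(1-x_*)n$ by more than $\gamma n$.
\end{proposition}
\begin{proof}
We may assume that $\gamma$ is small. By Lemma \ref{lem:near} it remains to treat $x\le1-\eta/3$, where $F,F'\ge\eta\ell/3$.

If $|x-x_*|>\gamma/2$, then $\Pr(\cA)\le e^{-\kappa n}$ by Lemma \ref{lem:mean} and Hoeffding's inequality. Also $\Pr(\cA)=O(nx)$, because $\cA$ requires some common contract to be demanded. Together these bounds make the integral against $\dd x/x$ exponentially small.

Let $|x-x_*|\le\gamma/2$. Except with probability $e^{-n^{1/4}}$, the counts $K$ and $K'$ are within $n^{2/3}$ of their means, which are $(1+o(1))nF/\ell$ and $(1+o(1))nF'/\ell$. This proves the second claim. It also shows that, up to a negligible error, the contribution of this range to \eqref{eq:second} is
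\[
(1+o(1))\frac{n^3}{\ell^2}\int_J\int_J\Big(\int\Pr(\cA)\frac{\dd x}{x}\Big)\dd Y\dd Y' .
\]
By Lemma \ref{lem:mean}, $g_n$ has a single root $\hat x$ in this range, and $\hat x\to x_*$. Substitute $x=\hat x+z/\sqrt n$. For bounded $z$ we have $\sqrt n\,g_n(x)=zg'(x_*)+o(1)$. The Poisson means change with $z$ by only $O(\ell/\sqrt n)$, so $\sigma$ is asymptotically constant. By \eqref{eq:lclt}, with \eqref{eq:tail} for domination, the inner integral is
\[
(1+o(1))\frac{\pi(Y)\pi(Y')}{n\,x_*|g'(x_*)|}.
\]
Since $x_*|g'(x_*)|=1-\rho$, Lemma \ref{lem:first} completes the proof.
\end{proof}

\subsubsection*{Trees and cycles}

View the Poisson market as a hypergraph $G$ whose vertices are the agents and hospitals. Each option is an edge joining its agent to the hospitals of its contracts. The edge has a {\bf mark} at each of these: its cost at the agent and the score at each hospital. Every vertex prefers small marks. We now describe the local limit of $G$.

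In the {\bf random tree}, each vertex has a Poisson process of child edges, and every child edge leads to new vertices. The intensities are the following multiples of Lebesgue measure on the marks. A single has edges to one hospital, and a couple has edges to two hospitals, with intensity $1$. A hospital has edges to a single with intensity $1-\alpha$. It has edges to a couple and another hospital with intensity $\alpha$, half of them for each member of the couple.

We give each vertex $w$ a {\bf threshold} $t_w$. A child edge is {\bf accepted} if its mark at each new vertex is below the threshold of that vertex, and
\begin{equation}\label{eq:rec}
t_w=\min\{\text{mark at $w$ of }e:\ e\text{ is an accepted child edge of }w\}.
\end{equation}
If the children have independent $\Exp(1)$ thresholds, then the marks at $w$ of the accepted edges form a Poisson process of rate $1$, so $t_w$ is again $\Exp(1)$. By Kolmogorov's extension theorem we can define thresholds on the whole tree so that \eqref{eq:rec} holds, and so that those in generation $j$ are independent $\Exp(1)$ variables, independent of the edges above them. Let
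\[
\nu_w(u)=\Pr(t_w>u\mid\text{the tree}).
\]
This function depends only on the subtree of $w$. Given the tree, disjoint subtrees have independent thresholds.

\begin{lemma}\label{lem:tree}
\begin{enumerate}
\item[(a)] $\E\nu_w(u)^2=e^{-u/x_w}$, where $x_w$ is $x_*$ for a hospital, $x_1$ for a single and $x_2$ for a couple.
\item[(b)] For a hospital $w$, almost surely $\nu_w(u)<1$ for all $u>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Run \eqref{eq:rec} twice on the same tree, starting from independent thresholds in generation $j$. The edges accepted in at least one run have rate $2$ minus the rate of those accepted in both. So the smaller of the two thresholds at a vertex is exponential. Its means $(z_0,z_1,z_2)$ at hospitals, singles and couples start at $(\frac12,\frac12,\frac12)$, and each generation applies the increasing map
\[
(z_0,z_1,z_2)\mapsto\Big(\frac1{2-(1-\alpha)z_1-\alpha z_0z_2},\ \frac1{2-z_0},\ \frac1{2-z_0^2}\Big).
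\]
The first step increases every coordinate, and the fixed point $(x_*,x_1,x_2)$ dominates the start. So the iterates increase to a fixed point with $z_0\le x_*$. Every fixed point has $g(z_0)=0$, so the limit is $(x_*,x_1,x_2)$. By martingale convergence, the probability that both runs exceed $u$ tends to $\E\nu_w(u)^2$ as $j\to\infty$.

(b) Let $t^-_w\le t^+_w$ be the endpoints of the support of $t_w$ given the tree, and let $p_e$ be the conditional probability that $e$ is accepted. Then $\nu_w(u)=\prod(1-p_e)$, over the child edges with mark at most $u$ at $w$. The sum of these $p_e$ has mean $u$, so it is finite. Hence $t^-_w$ is the first mark with $p_e>0$, and $t^+_w$ is the first mark with $p_e=1$. Almost surely, $p_e>0$ exactly when the marks of $e$ at its new vertices are below their values of $t^+$. Similarly $p_e=1$ exactly when they are below their values of $t^-$.

Let $b^\pm$ be the mean of $t^\pm$ at a hospital, and suppose that $b^->0$. The mean of $t^+$ is then $1/b^-$ at a single and $1/(b^-)^2$ at a couple. Computing the rate of edges with $p_e>0$ at a hospital gives
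\[
\frac1{b^-}=\frac{1-\alpha}{b^-}+\frac{\alpha\,b^+}{(b^-)^2}.
\]
As $\alpha>0$, this forces $b^+=b^-$. So $\nu_w$ takes only the values $0$ and $1$, and $\E\nu_w(u)^2=\E\nu_w(u)=e^{-u}$. This contradicts (a), since $x_*<1$. Thus $t^-_w=0$ almost surely.
\end{proof}

A {\bf cycle} of length $j$ consists of distinct vertices $w_1,\dots,w_j$ and distinct edges $e_1,\dots,e_j$, where $e_i$ joins $w_i$ to $w_{i+1}$ cyclically. Any third vertices of these edges must be distinct from each other and from the $w_i$, and no two of the edges may share a contract. A cycle of length $1$ is an option that names the same hospital twice. A cycle is {\bf directed} if, for one direction of travel, every $w_i$ has a smaller mark where the cycle enters it than where it leaves.

A {\bf shape} $\Gamma$ is a finite hypergraph with the same kinds of vertices and edges as $G$. Let $\beta(\Gamma)=(1-\alpha)^{\#\text{singles}}(\alpha/2)^{\#\text{couples}}$. Let $\Xi$ be a Poisson process of marked cycles with an independent random tree attached to every vertex, including the third vertices. Its intensity $\Lambda$ gives a cycle of shape $\Gamma$ the weight $\beta(\Gamma)/|\mathrm{Aut}\,\Gamma|$ times Lebesgue measure on the marks. Automorphisms must preserve the order of the two hospitals in a couple's edge. For a cycle of length $j$ with its trees, define
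\[
\delta=(-1)^j\prod_w\nu_w(m_w)\quad\text{if the cycle is directed,}\qquad\delta=0\quad\text{otherwise.}
\]
The product is over all its vertices, and $m_w$ is the largest mark of the cycle at $w$. Let $k\ge1$ be the number of hospitals among $w_1,\dots,w_j$.

\begin{lemma}\label{lem:delta}
We have $|\delta|<1$ almost everywhere. Over the cycles with a given value of $k$,
\[
\int\delta^2\dd\Lambda=\frac{\rho^k}k\qquad\text{and}\qquad\int|\delta|\dd\Lambda=\frac{(1+2\alpha)^k}k .
\]
\end{lemma}
\begin{proof}
The first claim is Lemma \ref{lem:tree}(b). A directed cycle is a cyclic sequence of $k$ steps from one hospital to the next, and it has $k$ possible starting points. There are three kinds of step.
\begin{itemize}
\item Two edges of a single, with weight $1-\alpha$.
\item Two edges of a couple, each with a third vertex that is a hospital. There are four choices of which members are involved, so the weight is $4\cdot\alpha/2=2\alpha$.
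\item One edge whose third vertex is a couple, with weight $2\cdot\alpha/2=\alpha$.
\end{itemize}
Integrate $\delta^2$ using Lemma \ref{lem:tree}(a). A vertex on the cycle contributes $\iint_{m<m'}e^{-m'/x_w}=x_w^2$, and a third vertex contributes $x_w$. So one step, with its initial hospital, contributes the right side of \eqref{eq:rho}. For $|\delta|$, replace every $x_w$ by $1$.
\end{proof}

For a measurable set $\mathcal S$ of cycles, let $\mathcal S_k$ consist of those with at most $k$ hospitals among the $w_i$, and define
\[
W_{\mathcal S}=\lim_{k\to\infty}\exp\Big(-\int_{\mathcal S_k}\delta\dd\Lambda\Big)\prod_{\xi\in\Xi\cap\mathcal S_k}(1+\delta(\xi)).
\]
The terms form a martingale with mean $1$ and second moments $\exp\int_{\mathcal S_k}\delta^2\dd\Lambda$, so the limit exists almost surely and in $L^2$. \emph{It is almost surely positive.} Indeed, every factor is positive, $\sum\delta(\xi)^2$ is finite, and the martingale $\sum_{\Xi\cap\mathcal S_k}\delta-\int_{\mathcal S_k}\delta\dd\Lambda$ is bounded in $L^2$ and so converges.

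Write $W$ for $W_{\mathcal S}$ when $\mathcal S$ is the set of all cycles. Then
\begin{equation}\label{eq:W}
\E W^2=\exp\sum_{k\ge1}\frac{\rho^k}k=\frac1{1-\rho},
\end{equation}
which is exactly the bound in Proposition \ref{prop:second}. Weighting the law of $\Xi$ by $W$ gives the Poisson process $\Xi^*$ with intensity $(1+\delta)\Lambda$.

We next relate $\delta$ to stability. Call a shape {\bf unicyclic} if each of its components is a cycle with finite trees attached. Give each vertex of a marked unicyclic shape $\Gamma$ an {\bf outside option}, which is a positive number. Let $\mu$ be a set of disjoint edges, none of which names a hospital twice. A vertex {\bf holds} its mark in $\mu$ if it is covered by $\mu$, and its outside option otherwise. Call $\mu$ {\bf stable} if all its marks are below the outside options, and every other edge has a mark that exceeds what the vertex holds. Let $Z(\Gamma)$ be the expected number of stable sets when the outside options are independent $\Exp(1)$ variables.

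\begin{lemma}\label{lem:Z}
Attach an independent random tree to each vertex of a marked unicyclic shape $\Gamma$. Then $Z(\Gamma)=\E\prod(1+\delta)$, where the product is over the components.
\end{lemma}
\begin{proof}
We may assume that $\Gamma$ is connected. Take the outside option of each vertex to be its threshold in the attached tree. Consider an outermost edge of $\Gamma$ off the cycle. If it beats the outside options of all its new vertices, it acts as one more outside option for its parent. Otherwise it is never used and never blocks. Either way we can remove it without changing the number of stable sets. In the end only the cycle remains, and its outside options are the thresholds \eqref{eq:rec} of the combined trees.

Discard the edges that lose to an outside option. Suppose that an edge was discarded or that the cycle is not directed. Then the preferences between adjacent edges are acyclic, and choosing undominated edges greedily gives the unique stable set. Otherwise a stable set must take alternate edges, so there are two if $j$ is even and none if $j$ is odd. Given the trees, the expected number is therefore $1+\delta$.
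\end{proof}

\subsubsection*{Conditioning on cycles}

For an integer $M\ge2$, let $G_M$ consist of the edges of $G$ whose marks are all at most $M$.

\begin{lemma}\label{lem:count}
\begin{enumerate}
\item[(a)] Fix a configuration of options. Suppose that in each component the contracts, viewed as links between agents and hospitals, contain a closed path. Under both $\Pr$ and $\Q$, its expected number of copies in $G_M$ is $o(1)$, unless it is unicyclic and no two of its options share a contract.
\item[(b)] Let $\Gamma$ be unicyclic, and let $R$ be a box of mark vectors with entries at most $M$. Count the embeddings of $\Gamma$ in $G$ that have marks in $R$ and no shared contracts. Their expected number tends to $\beta(\Gamma)\int_R1$ under $\Pr$, and to $\beta(\Gamma)\int_RZ(\Gamma)$ under $\Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Suppose the configuration has $V$ vertices and $N$ contracts, and the sizes of its options add up to $N'$. Then $V\le N\le N'$. Under $\Pr$, each contract contributes $O(\ell/n)$ and each option of size $r$ contributes $O(\ell^{-r})$. So the expected number of copies is $O(n^{V-N}\ell^{N-N'})$, which is $o(1)$ unless $V=N=N'$.

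Under $\Q$ the same bound holds by (Q1) and (Q3). An assigned contract contributes only $O(1/n)$. This saving of $\ell$ per contract makes up for the factor $\ell^{-r}$ that an assigned option lacks.

(b) There are $(\beta(\Gamma)+o(1))n^V$ ways to place the vertices. Under $\Pr$ an edge of size $r$ has density $(1+o(1))n^{-r}$ in its marks, and these sizes add up to $V$. This gives the first limit.

Under $\Q$, sum over the set $\mu$ of edges of $\Gamma$ that are assigned options. The cases in which a contract of any other edge is assigned are negligible, as in (a). By (Q1) and (Q2), an edge of $\mu$ has density $(1+o(1))n^{-r}\prod e^{-m}$, where the product is over its marks $m$. The factor $\prod e^{-m}$ is the probability that these marks beat independent $\Exp(1)$ outside options. The cutoffs and assigned costs of the uncovered vertices converge to independent $\Exp(1)$ variables, and play the role of their outside options. By (Q3), each other edge has density $(1+o(1))n^{-r}$ if one of its marks exceeds what the vertex holds, and $0$ otherwise. Summing over $\mu$ gives $Z(\Gamma)$. The upper bound in (Q3) justifies passing to the limit.
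\end{proof}

Consider a cycle of $G_M$ of length at most $M$. Its {\bf interior} is the set of vertices reachable from it by fewer than $M$ edges of $G_M$. Its {\bf view} is the isomorphism class of the edges of $G_M$ that meet the interior, with marks rounded up to multiples of $2^{-M}$ and with any shared contracts recorded. There are countably many views. Let $\bN_M(G)$ list the number of cycles with each view, and define $\bN_M(\Xi)$ in the same way.

\begin{lemma}\label{lem:views}
The law of $\bN_M(G)$ converges in total variation to that of $\bN_M(\Xi)$ under $\Pr$, and to that of $\bN_M(\Xi^*)$ under $\Q$.
\end{lemma}
\begin{proof}
By the Mecke equation and Lemma \ref{lem:Z}, the two limits in Lemma \ref{lem:count}(b) are the expected numbers of embeddings of $\Gamma$ in $\Xi$ and in $\Xi^*$, with different components mapped to different points.

Fix a finite list of views that occur in $\Xi$, and let $\Gamma$ be the disjoint union of their shapes. We count tuples of distinct cycles with these views. Tuples whose views overlap are negligible by Lemma \ref{lem:count}(a). Up to a fixed symmetry factor, the others are the embeddings of $\Gamma$ that have marks in the prescribed box and no further edge of $G_M$ at an interior vertex.

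Apply the Bonferroni inequalities to the number of further edges. Each term counts embeddings of $\Gamma$ with $i$ edges added. By Lemma \ref{lem:count}, only pendant additions survive, and the term converges to the corresponding term for $\Xi$ or $\Xi^*$. The limiting terms are $O(b^i/i!)$ for some constant $b$, since $Z$ is at most $2$ per component. So all joint factorial moments of the counts converge to those of the independent Poisson counts in the limit.

Finally, by Lemma \ref{lem:count}(b), the expected total number of cycles converges to its finite value in the limit. So the views outside a large finite list, including those that do not occur in $\Xi$, have small expected total count.
\end{proof}

\begin{proposition}\label{prop:limit}
For every $M$, the pair $(L,\bN_M(G))$ converges in distribution to $(W,\bN_M(\Xi))$.
\end{proposition}
\begin{proof}
The $\sigma$-fields generated by the $\bN_{M'}(\Xi)$ increase with $M'$ and generate that of $\Xi$. So for every $\epsilon>0$ there are $M'\ge M$ and a bounded function $f$ with $\E(W-f(\bN_{M'}(\Xi)))^2<\epsilon$. Write $f_n=f(\bN_{M'}(G))$ and $f_\infty=f(\bN_{M'}(\Xi))$. Lemma \ref{lem:views} gives $\E f_n^2\to\E f_\infty^2$ and $\E[Lf_n]=\E_\Q f_n\to\E[Wf_\infty]$. Proposition \ref{prop:second} and \eqref{eq:W} give $\limsup\E L^2\le\E W^2$. Therefore
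\[
\limsup\E(L-f_n)^2\le\E(W-f_\infty)^2<\epsilon .
\]
The pair $(f_n,\bN_M(G))$ converges in distribution to $(f_\infty,\bN_M(\Xi))$, and $\epsilon$ is arbitrary.
\end{proof}

\subsubsection*{Returning to the original market}

Two contracts between the same doctor and hospital are {\bf twins}. Let $\cE_M$ be the event that no two twins both belong to edges of $G_M$. It is the intersection of events $\cE_{M,a}$ that each concern one agent.

Put $T=\log^2n$. We {\bf prune} the Poisson market as follows. First discard all contracts with score above $T$. The {\bf height} of a remaining contract is the least $m$ such that it belongs to a remaining option with all marks at most $m$, or $\infty$ if it belongs to none. From each set of twins keep only the one of least height, breaking ties by score.

The original random market can be generated by giving each doctor one contract with each hospital, with an independent exponential score of rate $\ell/n$, and drawing costs as before.

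\begin{lemma}\label{lem:prune}
For fixed $M$, the pruned market conditioned on $\cE_M$ is within $o(1)$, in total variation, of the original market restricted to scores at most $T$.
\end{lemma}
\begin{proof}
In both markets the agents are independent, so consider one agent. Its original restricted law is also obtained from its Poisson law by keeping one contract from each set of twins, namely the one of least score.

Take any rule that keeps one contract from each set of twins. At a configuration with $N$ contracts and no twins, the resulting law has density between $1$ and $e^{N\ell T/n}$ relative to the Poisson law. The lower bound holds because configurations without twins are unchanged. For the upper bound, sum over all ways to select one contract for each occupied doctor--hospital pair. By the Mecke equation, this removes the factor $e^{-\ell T/n}$ for each such pair.

Configurations without twins satisfy $\cE_{M,a}$, and twins have probability $O(\ell^2T^2/n)$. So the ratio of the two laws in the lemma is $\exp(O((N+\ell T)\ell T/n))$. As $N$ is dominated by a Poisson variable of mean $2\ell T$, their squared Hellinger distance is $O(\ell^4T^4/n^2)$. The sum over the agents tends to $0$.
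\end{proof}

Call a clearing vector {\bf good} if pruning removes none of the contracts it demands, and {\bf bad} otherwise. A good vector has all its cutoffs at most $T$. It is still clearing after pruning, since removing undemanded contracts changes no demand.

\begin{lemma}\label{lem:bad}
There is a constant $b$, independent of $M$, such that $\Q(\text{bad},\cE_M)\le\frac bM\Q(\cE_M)+o(1)$.
\end{lemma}
\begin{proof}
By (Q1), with probability $1-o(1)$ we have $\max_hy_h\le T$ and $\sum_hy_h^4\le25n$. Condition on such a vector $y$ and on the assignment, and write $\Q'$ for the conditional law. Let $m_a$ be the largest mark of the option assigned to $a$.

If an assigned contract of $a$ is removed, then it has a twin that lies in an option with all marks at most $m_a$. On $\cE_M$ this forces $m_a>M$. Let $\mathcal D_a$ be the event that such a twin exists and $m_a>M$. By (Q3), given $m_a=m$, the expected number of such options is at most $(\ell m/n)(m/\ell)$ for a single and $2(\ell m/n)(\ell m+1)(m/\ell^2)$ for a couple. Both are at most $4(m+1)^3/n$. So by (Q2),
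\[
\sum_a\Q'(\mathcal D_a)\le\frac4{Mn}\sum_a\E_{\Q'}(m_a+1)^4=O(1/M).
\]
The agents are independent under $\Q'$, and $\Q'(\cE_{M,a})\ge1/2$ for large $n$ by (Q3). Hence $\Q'(\mathcal D_a\cap\cE_M)\le2\,\Q'(\mathcal D_a)\,\Q'(\cE_M)$. Sum over $a$ and remove the conditioning.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cT$ be the set of cycles of length $2$ that pass through an agent and a hospital, and whose two contracts at that hospital are twins. Let $\cT_M$ consist of those with marks at most $M$. By Lemma \ref{lem:count}(a), up to an event of probability $o(1)$ under both $\Pr$ and $\Q$, the event $\cE_M$ says that $G$ has no cycle in $\cT_M$. This is a function of $\bN_M(G)$, and $\Pr(\cE_M)\to e^{-\Lambda(\cT_M)}>0$.

These cycles have $k=1$, so $\int_\cT|\delta|\dd\Lambda\le3$ by Lemma \ref{lem:delta}. Lemma \ref{lem:views} and Proposition \ref{prop:limit} therefore give two facts. First, $\limsup\Q(\cE_M)/\Pr(\cE_M)\le e^3$. Second, given $\cE_M$, the variable $L$ converges in distribution to
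\[
W_{\cT_M^c}\exp\Big(-\int_{\cT_M}\delta\dd\Lambda\Big)\ \ge\ e^{-3}\,W_{\cT^c_M}.
\]
As $M\to\infty$, the variable $W_{\cT_M^c}$ tends almost surely to $W_{\cT^c}$, which is positive.

Fix $\epsilon>0$, and choose $\kappa_0>0$ with $\Pr(W_{\cT^c}\le2e^3\kappa_0)<\epsilon$. For all large $M$,
\[
\limsup_n\Pr(X\le2\kappa_0\E X\mid\cE_M)<\epsilon .
\]
By Lemma \ref{lem:bad}, the expected number of bad vectors given $\cE_M$ is at most $(be^3/M+o(1))\E X$. Fix $M$ so large that $be^3/M<\epsilon\kappa_0$, and apply Markov's inequality. For large $n$ we obtain
\begin{equation}\label{eq:good}
\Pr(\text{at least }\kappa_0\E X\text{ of the vectors counted by $X$ are good}\mid\cE_M)\ge1-2\epsilon .
\end{equation}
Whether a vector with cutoffs at most $T$ is clearing depends only on the contracts with scores at most $T$. So by Lemmas \ref{lem:prune} and \ref{lem:cutoff}, the original market has at least $\kappa_0\E X$ stable matchings with probability at least $1-3\epsilon$. Since $\kappa_0\E X>0$ and $\epsilon$ is arbitrary, the theorem follows.
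\end{proof}

\section{Stable Matchings Are Far from Unique}

The same proof describes the set of stable matchings.

\begin{theorem}\label{thm:many}
Consider a tight sequence of random markets with share $\alpha$.
\begin{enumerate}
\item For every $\epsilon>0$ there is a $\kappa>0$ such that, for large $n$, with probability at least $1-\epsilon$ the number of stable matchings is at least
\[
\frac{\kappa\,n}{(d+1)\log(n/(d+1))}.
\]
\item For every $\gamma>0$, with probability tending to $1$ there are two stable matchings such that each is strictly preferred to the other by between $(1-x_*-\gamma)n$ and $(1-x_*+\gamma)n$ hospitals.
\end{enumerate}
\end{theorem}
\begin{proof}
The first part is the end of the last proof together with Lemma \ref{lem:first}.

For the second, take $M$ and $\kappa_0$ as in \eqref{eq:good}. Given $\cE_M$, with probability at least $1-2\epsilon$ there are at least $\kappa_0\E X(\kappa_0\E X-1)$ ordered pairs of distinct good vectors. By Proposition \ref{prop:second}, the expected number of pairs with $K$ or $K'$ outside the stated range is $O(\E X)$. This remains true given $\cE_M$, whose probability is bounded below. Since $\E X\to\infty$, with conditional probability at least $1-2\epsilon-o(1)$ some good pair has both $K$ and $K'$ in the range. These are the numbers of hospitals with $y_h>y'_h$ and with $y_h<y_h'$, that is, the numbers that strictly prefer one matching or the other. Lemmas \ref{lem:prune} and \ref{lem:cutoff} carry the pair over to the original market.
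\end{proof}

The two matchings differ at about $2(1-x_*)n$ hospitals. For $\alpha=1/10$ we have $x_*\approx0.92$, so this is about $16\%$ of the hospitals. With equally many singles and couples, $\alpha=2/3$ and $x_*\approx0.695$, and it is about $61\%$.

\section{Conclusion}

A constant fraction of couples does not in itself prevent stability. In the uniform model, the failure found by \citet{ABH10} disappears when the spare positions are removed. The short cycles that cause it are still present, but each one only lowers the number of stable matchings by a finite factor.

Our theorems assume unit capacities and complete, uniformly random preferences, so they are not a model of any particular clearinghouse. Larger capacities and correlated preferences remain open. So does a small positive excess of positions, where we conjecture that an excess of $o(n)$ still gives existence with high probability. For a shortage of order $n$, the count in Lemma \ref{lem:first} no longer diverges, which suggests that the condition $d=o(n)$ is necessary; we have not proved this.

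The main open problem is algorithmic. We do not know whether the algorithm of \citet{RP}, or any polynomial-time algorithm, finds the stable matchings of Theorem \ref{thm:main}. If none does, then the real limit on the number of couples in a tight market is computational.

\end{document}
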